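\documentclass{amsart}
\usepackage{amssymb}

\newtheorem{pro}{Proposition}[section]
\newtheorem{thm}[pro]{Theorem}
\newtheorem{lem}[pro]{Lemma}
\newtheorem{cnj}[pro]{Conjecture}
\newtheorem{cor}[pro]{Corollary}
\numberwithin{equation}{section}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\I}{\mathcal{I}}
\newcommand{\A}{\mathcal{A}}
\newcommand{\B}{\mathcal{B}}
\newcommand{\LL}{\mathcal{L}}
\newcommand{\PP}{\mathcal{P}}
\newcommand{\W}{\mathcal{W}}
\newcommand{\fsl}{\mathfrak{sl}}
\newcommand{\Sp}{\mathrm{Sp}}
\newcommand{\Mod}{\mathrm{Mod}}
\newcommand{\Hom}{\mathrm{Hom}}

\title{Second homology of the genus 3 Torelli group}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We show that the second integral homology group of the Torelli group of a closed surface of genus 3 is finitely generated. It had been conjectured that it is not. A corollary is that the level subgroups of the genus 3 mapping class group have bounded second Betti number.
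\end{abstract}

\maketitle

\section{Introduction}

Let $\Sigma_g$ be a closed oriented surface of genus $g$, with mapping class group $\Mod_g$. The \emph{Torelli group} $\I_g$ is the kernel of the action of $\Mod_g$ on $H_1(\Sigma_g;\Z)$.

Mess \cite{Me} showed that $\I_2$ is free of infinite rank, and Johnson \cite{J1} showed that $\I_g$ is finitely generated for $g\geq 3$. Whether $\I_3$ is finitely presented is an old problem \cite[Problem 2.9]{K}. The natural route to a negative answer is the following conjecture, stated in \cite{G1}.

\begin{cnj}\label{conj}
The group $H_2(\I_3;\Z)$ is not finitely generated.
\end{cnj}

There is a good deal of evidence for it. Neither $H_3(\I_3;\Z)$ nor $H_4(\I_3;\Z)$ is finitely generated (see \cite{Me} for the first, which is due to Johnson and Millson, and \cite{BBM} for the second). Gaifullin \cite{G1} showed that, in the spectral sequence for the action of $\I_3$ on the complex of cycles, the term $E^3_{0,2}$ is not finitely generated. This left only one differential between his result and Conjecture \ref{conj}.

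In higher genus the results point the other way. Minahan and Putman \cite{MP} computed $H_2(\I_g;\Q)$ for large $g$, and Gaifullin \cite{G2} proved that $H_k(\I_g;\Z)$ is finitely generated for $k\leq g-2$. The case $k=2$, $g=3$ lies just outside this range, in the same position as Mess's infinitely generated group $H_1(\I_2;\Z)$. We show that Conjecture \ref{conj} is false.

\begin{thm}\label{main}
The group $H_2(\I_3;\Z)$ is finitely generated.
\end{thm}

We record three consequences.

\begin{cor}
The group $H_k(\I_3;\Z)$ is finitely generated if and only if $k\neq 3,4$.
\end{cor}

\begin{proof}
The cohomological dimension of $\I_3$ is 4 by \cite{BBM}, and the cases $k=1,3,4$ were recalled above.
\end{proof}

\begin{cor}
The group $H_2(\I_g;\Z)$ is finitely generated for every $g$.
\end{cor}

\begin{proof}
It vanishes for $g\leq 2$, and \cite{G2} applies for $g\geq 4$.
\end{proof}

\begin{cor}
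There is a constant $C$ such that $b_2(\Gamma)\leq C$ for every finite index subgroup $\Gamma$ of $\Mod_3$ which contains $\I_3$.
\end{cor}

\begin{proof}
Put $\bar\Gamma=\Gamma/\I_3$. By \cite{J2}, $H^1(\I_3;\Q)$ is a non-trivial irreducible algebraic representation of $\Sp_6$. Borel's theorem, which holds for $\bar\Gamma$ in degrees less than 3 (see \cite{Ts}), gives $H^2(\bar\Gamma;\Q)=\Q$ and $H^1(\bar\Gamma;H^1(\I_3;\Q))=0$. So $b_2(\Gamma)\leq 1+b_2(\I_3)$ by the Hochschild--Serre spectral sequence.
\end{proof}

We do not decide whether $\I_3$ is finitely presented.

The central step of the proof concerns a question like one studied by Masters \cite{Ma}. To find homology in covers of genus 2 bundles, he asked which homology classes of a cover of the fiber are fixed by a large group of mapping classes. He answered this by passing to a once-punctured torus, where two Dehn twists generate the group and the effect of each can be read off from the lifts of its curve. We ask the corresponding question for the action of $\I_2$ on an infinite abelian cover of the space of pairs of points in $\Sigma_2$. We answer it on a four-holed sphere, where two twists also generate the group. Masters found many fixed classes. Here almost nothing survives (Proposition \ref{coinv}), and this is what makes $H_2(\I_3)$ small.

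Two ingredients are borrowed. The plan of studying one transvection at a time and then applying bounded generation of the symplectic group is Gaifullin's \cite{G2}. The complex of cycles is due to Bestvina, Bux and Margalit \cite{BBM}. Abelian covers also enter the study of curve stabilizers in \cite{MP}.

\section{Transvections and finite classes: generalities}

From now on $\Sigma=\Sigma_3$, $\I=\I_3$, $H=H_1(\Sigma)$ and $\Sp=\Sp(H)$. Homology is integral unless other coefficients are shown. Curves are simple, essential and taken up to isotopy, and we often use one letter for an oriented curve and its homology class. The stabilizer in $\I$ of a multicurve $M$ is written $\I_M$. For the Birman exact sequence, the lantern relation and other standard facts we refer to \cite{FM}.

For $y\in H$ let $t_y(w)=w+\langle w,y\rangle y$, with signs chosen so that the Dehn twist $T_a$ induces $t_a$. If $\langle y,z\rangle=0$, put $t_{y,z}=t_{y+z}t_y^{-1}t_z^{-1}$, so that
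$$t_{y,z}(w)=w+\langle w,y\rangle z+\langle w,z\rangle y.$$
Let $L\subset H$ be an isotropic summand with basis $\{y_i\}$. The $t_y$ with $y\in L$ generate a free abelian group $U(L)$, with basis the $t_{y_i}$ and the $t_{y_i,y_j}$ for $i<j$. We have
\begin{equation}\label{expand}
t_{\sum n_iy_i}=\prod_i t_{y_i}^{\,n_i^2}\prod_{i<j}t_{y_i,y_j}^{\,n_in_j}.
\end{equation}
If $L$ has rank 3, then $U(L)$ is the whole pointwise stabilizer of $L$. The following remark will be used often.

\begin{lem}\label{pants}
If three non-separating curves bound a pair of pants and span $L$, then every element of $U(L)$ is induced by a multitwist along them.
\end{lem}

\begin{proof}
Up to sign their classes are $y$, $z$ and $y+z$.
\end{proof}

Let $t$ be an automorphism of an abelian group. Call an element $z$ \emph{$t$--finite} if the elements $t^kz$, $k\in\Z$, generate a finitely generated group. Equivalently, $\phi(t)z=0$ for some integer polynomial $\phi$ whose leading and constant coefficients are $\pm1$. We call such polynomials \emph{admissible}. They are closed under products. So the $t$--finite elements form a subgroup, and the property that all elements are $t$--finite passes to subgroups, quotients and extensions. If $z$ is finite for each of several commuting automorphisms, then it is finite for any product of their powers.

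The next lemma is the reduction used in \cite{G2}.

\begin{lem}\label{bounded}
Suppose that, for each primitive $x\in H$, every element of $H_2(\I)$ is $t_x$--finite. Then $H_2(\I)$ is finitely generated.
\end{lem}

\begin{proof}
We first check that $H_2(\I)$ is a finitely generated $\Z[\Sp]$--module. Since $\Mod_3$ has type $FP_\infty$, the homology of $\I$ is computed by a complex of finitely generated free $\Z[\Sp]$--modules. The groups $H_0(\I)$ and $H_1(\I)$ are finitely generated over $\Z$, and $\Sp$ has type $FP_\infty$, so they are modules of type $FP_\infty$. If two terms of a short exact sequence have this type, so does the third. Hence the 0--boundaries, the 1--cycles, the 1--boundaries and the 2--cycles have it, in turn.

By Tavgen's theorem \cite{Ta}, every element of $\Sp$ is a product of a bounded number of powers of elementary root matrices. These matrices have the form $t_y$ or $t_{y,z}$, with $y,z$ in a symplectic basis, and $t_{y,z}^k=t_{y+z}^kt_y^{-k}t_z^{-k}$. Thus
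$$\Sp=\langle t_{x_m}\rangle\cdots\langle t_{x_1}\rangle$$
for some primitive $x_1,\dots,x_m$. Let $A_0$ be the subgroup spanned by a finite set of module generators, and let $A_i$ be spanned by the translates of $A_{i-1}$ under $\langle t_{x_i}\rangle$. Each $A_i$ is finitely generated, and $A_m=H_2(\I)$.
\end{proof}

We also need a fact from commutative algebra. Let $V=\Z^4$ with its symplectic form, and let $\Lambda=\Z[V]$. For $p$ a prime or zero, let $F_p$ be the field of fractions of $\Lambda/p\Lambda$.

\begin{lem}\label{support}
Let $A$ be a finitely generated $\Lambda$--module whose annihilator is invariant under $\Sp(V)$. If $A\otimes_\Lambda F_p=0$ for all $p$, then $A$ is finitely generated over $\Z$.
\end{lem}

\begin{proof}
Let $\mathfrak q$ be one of the finitely many primes minimal over the annihilator. It is preserved by a finite index subgroup $\Gamma$ of $\Sp(V)$. It suffices to show that the character $\chi\colon V\to(\Lambda/\mathfrak q)^\times$ has finite image. Indeed $\Lambda/\mathfrak q$ is then finitely generated over $\Z$, and $A$ has a finite filtration by quotients of such rings.

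Suppose the image is infinite. Since $\Gamma$ acts irreducibly on $V\otimes\Q$, $\chi$ is injective. Let $\sum c_v\,v\in\mathfrak q$. Choose $y\neq0$ in $V$ so that $t_y\in\Gamma$ and the integers $\langle v,y\rangle$, for $c_v\neq0$, are distinct. Then
$$\sum c_v\,\chi(v)\,\chi(y)^{k\langle v,y\rangle}=0\quad\text{for all }k,$$
and by Vandermonde's determinant each $c_v$ vanishes in $\Lambda/\mathfrak q$. So $\mathfrak q=p\Lambda$ for some $p$. As $A_{\mathfrak q}\neq0$, Nakayama's lemma gives $A\otimes F_p\neq0$, a contradiction.
\end{proof}

\section{Reduction to a four-holed sphere}

Let $X$ be a closed surface of genus 2, and identify $H_1(X)$ with $V$. Fix $p$ and put $F=F_p$. We regard the tautological character $\chi\colon V\to F^\times$ as a local system on $X$.

Let $Y$ be either $X$, or a connected subsurface of negative Euler characteristic whose boundary curves are non-separating in $X$. Then $H_*(Y;\chi)$ is a non-zero vector space $W_Y$ concentrated in degree one, and the intersection pairing identifies $H_1(Y;\chi^{-1})$ with $W_Y^*$.

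Let $C(Y)$ be the space of ordered pairs of distinct points in the interior of $Y$, and let $\LL=\chi\boxtimes\chi^{-1}$. Along the diagonal of $Y\times Y$, the system $\LL$ is canonically trivial. A diffeomorphism of $Y$ acting trivially on $H_1(Y)$ lifts to $\chi$, uniquely up to a scalar. It therefore has a \emph{canonical lift} to $\LL$, which respects the trivialization along the diagonal.

By the K\"unneth formula, $H_*(Y\times Y;\LL)$ equals $W_Y\otimes W_Y^*$, in degree two. Intersection with the diagonal maps this onto $H_0(Y;F)$, by the trace. So the Gysin sequence of the diagonal gives
\begin{equation}\label{h1}
H_1(C(Y);\LL)=0,
\end{equation}
and an equivariant exact sequence
\begin{equation}\label{gysin}
0\longrightarrow H_1(Y;F)\stackrel{\tau}{\longrightarrow}H_2(C(Y);\LL)\longrightarrow\fsl(W_Y)\longrightarrow0 .
\end{equation}
Here $\tau$ sends a chain in $Y$ to the tube of small circles linking the diagonal along it.

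\begin{pro}\label{coinv}
The coinvariants of $\I_2$ on $H_2(C(X);\LL)$ vanish.
\end{pro}

Let $d$ be any non-separating curve in $X$. Choose $b_1,b_2$ so that $b_1\cup b_2\cup d$ cuts $X$ into two pairs of pants $P'$ and $P''$, with $[d]=[b_1]+[b_2]$. Let $P=P'\cup_dP''$ be the four-holed sphere obtained by cutting $X$ along $b_1\cup b_2$. Write $W=W_P$ and $s_i=\chi(b_i)$. The elements $s_1,s_2$ are algebraically independent.

The pure mapping class group $G$ of the interior of $P$ acts trivially on $H_1(P)$, so it acts on the sequence (\ref{gysin}) for $P$. It is generated by $T_d$ and $T_c$, for a curve $c$ which separates $X$. The lantern relation reads $T_cT_dT_{d'}=1$, where $[d']=[b_1]-[b_2]$. Let $N$ be the normal closure of $T_c$ in $G$. It is generated by twists about curves which separate $X$.

\begin{lem}\label{sl}
The coinvariants $\fsl(W)_N$ vanish.
\end{lem}

\begin{proof}
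Since $\chi(d)\neq1$, we have $W=W_{P'}\oplus W_{P''}$, a sum of two lines. The lift of $T_d$ to $\chi$ which is the identity over $P'$ is multiplication by $\chi(d)^{\pm1}$ over $P''$. So $T_d$ is diagonalizable on $\fsl(W)$, with eigenvalues $1$ and $(s_1s_2)^{\pm1}$. The image of $T_d-1$ is the plane
$$\Pi_d=\Hom(W_{P'},W_{P''})\oplus\Hom(W_{P''},W_{P'}).$$
In the same way $T_{d'}$ has eigenvalues $1$ and $(s_1/s_2)^{\pm1}$, and determines a plane $\Pi_{d'}$.

On $\fsl(W)_N$ the two twists are inverse to each other. Comparing eigenvalues shows that both act trivially there. So $\fsl(W)_N$ is a quotient of $\fsl(W)/(\Pi_d+\Pi_{d'})$, and it is enough to show that $\Pi_d\neq\Pi_{d'}$.

The two summands of $\Pi_d$ make up its set of singular elements. If the planes were equal, each summand would therefore be an eigenline for $T_{d'}$ as well, and $T_c$ would have an eigenvalue $s_1^{\pm2}$ or $s_2^{\pm2}$. But $\chi(c)=1$, so $T_c$ has a lift to $\chi$ which is the identity off an annulus, and this lift satisfies $(T_c-1)^2=0$ on $W$.
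\end{proof}

\begin{lem}\label{tube}
The class $\tau(d)$ vanishes in $H_2(C(P);\LL)_N$.
\end{lem}

\begin{proof}
By Lemma \ref{sl}, these coinvariants are spanned by the image of $\tau$, so $T_d$ acts trivially on them. It is now enough to find a class $z$ with $T_dz-z=\pm\tau(d)$.

Take $T_d$ to be supported in a thin annulus about $d$, and remove that annulus from $P'$ and $P''$. Let $\gamma$ be an arc from a point of $P''$ to a point of $P'$, crossing $d$ once. The tube $\tau(\gamma)$ has boundary $m'-m''$, where $m'\subset C(P')$ and $m''\subset C(P'')$ are small circles. By (\ref{h1}) there are chains $z'$ in $C(P')$ and $z''$ in $C(P'')$, with coefficients in $\LL$, such that $\partial z'=m'$ and $\partial z''=m''$. Put
$$z=\tau(\gamma)-z'+z''.$$
The canonical lift of $T_d$ is the identity over $P'\times P'$ and over $P''\times P''$, so it fixes $z'$ and $z''$. Hence $T_dz-z$ is the class $\tau(T_d\gamma-\gamma)=\pm\tau(d)$.
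\end{proof}

\begin{proof}[Proof of Proposition \ref{coinv}]
Since $s_1,s_2\neq1$, the inclusion $P\subset X$ induces an isomorphism $W\to W_X$. Each element of $N$ extends to an element of $\I_2$, compatibly with canonical lifts. By Lemma \ref{sl} and (\ref{gysin}), the coinvariants are spanned by the classes $\tau(d)$, for $d$ non-separating. These vanish by Lemma \ref{tube}.
\end{proof}

\section{Classes carried by a curve}

\begin{pro}\label{curve}
Let $a$ be a non-separating curve in $\Sigma$, and let $y\in a^\perp$. Every class in the image of $H_2(\I_a)\to H_2(\I)$ is fixed by $t_a$ and is $t_{a,y}$--finite.
\end{pro}

\begin{proof}
The first claim holds because $T_a$ centralizes $\I_a$.

Cut $\Sigma$ along $a$ and collapse the two boundary circles. This gives a genus 2 surface $X$ with two marked points. Its pure mapping class group $\Gamma$ is the stabilizer of the oriented curve $a$, modulo $T_a$. An element of $\Sp$ which is trivial on $a^\perp$ is a power of $t_a$. So $\I_a$ is identified with the kernel of the action of $\Gamma$ on $a^\perp$.

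The kernel of $\Gamma\to\Mod_2$ is $B=\pi_1C(X)$. Let $\delta\colon B\to V=a^\perp/a$ send a pair of loops to the difference of their homology classes. An element $u\in B$ acts on $a^\perp$ by $w\mapsto w\pm\langle w,\delta(u)\rangle a$. Putting $K=\ker\delta$, we obtain an exact sequence
\begin{equation}\label{ext}
1\longrightarrow K\longrightarrow\I_a\longrightarrow\I_2\longrightarrow1 .
\end{equation}
We also see that $t_{a,y}$ is induced by a lift of some $u\in B$.

Since $C(X)$ is aspherical, $H_q(K)=H_q(C(X);\Lambda)$, which is a finitely generated $\Lambda$--module. The group $\I_a$ acts $\Lambda$--linearly on it, and $\Gamma$ acts semilinearly. So
$$A_1=H_1(K)\quad\text{and}\quad A_2=H_2(K)_{\I_2}$$
have $\Sp(V)$--invariant annihilators. We claim that both are finitely generated over $\Z$.

The localization of $\Lambda$ at $p\Lambda$ is a discrete valuation ring or a field. By the universal coefficient theorem, the map
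$$H_q(K)\otimes_\Lambda F_p\longrightarrow H_q(C(X);\LL)$$
is injective, and it is onto if $H_{q-1}(K)$ localizes to zero. Thus (\ref{h1}) and Lemma \ref{support} prove the claim for $A_1$. In particular $A_1$ localizes to zero, and the map is an isomorphism for $q=2$.

Represent an element of $\I_2$ by a diffeomorphism which is the identity on a disk containing the marked points. This lifts it to $\I_a$. The action of the lift on $H_2(K)$ corresponds to the action on $H_2(C(X);\LL)$ by the canonical lift, since both use the lift to $\LL$ which is the identity over pairs of points of the disk. So $A_2\otimes F_p=0$ by Proposition \ref{coinv}, and Lemma \ref{support} proves the claim for $A_2$.

Conjugation by $u$ preserves (\ref{ext}) and is trivial on $\I_2$. It therefore acts on the terms
$$A_2,\qquad H_1(\I_2;A_1),\qquad H_2(\I_2;\Z)$$
of the Hochschild--Serre spectral sequence through its action on the coefficients. By the claim, each term is killed by an admissible polynomial in $u$. The product of the three polynomials kills $H_2(\I_a)$.
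\end{proof}

A separating curve $c\subset\Sigma$ bounds a one-holed torus, which we call its \emph{handle}. Pushing the handle around the rest of the surface gives a finitely generated subgroup $D_c$ of $\I$. It is the disk-pushing subgroup of the genus 2 side, it centralizes $T_c$, and it is the identity on the handle. For $g\in D_c$, let $\{T_c,g\}\in H_2(\I)$ be the class of the torus determined by this commuting pair.

\begin{cor}\label{torus}
The class $\{T_c,g\}$ is $t_x$--finite for every $x\in H$.
\end{cor}

\begin{proof}
Write $x=x'+x''$, with $x'$ carried by the handle and $x''$ by its complement. Then $t_x=t_{x'}t_{x''}t_{x',x''}$, and the factors commute.

The map $g\mapsto\{T_c,g\}$ is a homomorphism on $D_c$. Its image is finitely generated and is preserved by the stabilizer of $c$, hence by $t_{x'}$ and $t_{x''}$. Now choose a curve $a$ in the handle with $x'=ka$. Then $\{T_c,g\}$ comes from $H_2(\I_a)$, and Proposition \ref{curve} applies to $t_{x',x''}=t_{a,kx''}$.
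\end{proof}

\section{The remaining classes}

Fix a primitive $x\in H$. In this section \emph{finite} means $t_x$--finite. We use the complex of cycles $\B$ associated to $x$. Its definition, and the facts about its cells which we need, are collected in the appendix.

The action of $\I$ on $\B$ gives a spectral sequence \cite[VII.7]{Br}
$$E^1_{p,q}=\bigoplus_M H_q(\I_M)\ \Longrightarrow\ H_{p+q}(\I),$$
where $M$ runs over representatives of the orbits of $p$--cells. The stabilizer of $x$ in $\Sp$ acts on it. A $p$--cell $M$ and an element $h\in\I_M$ determine an element $(M,h)\in E^1_{p,1}$. We extend this notation linearly to chains of cells fixed by $h$. Then $d^1(M,h)=(\partial M,h)$, and a mapping class $f$ fixing $x$ sends $(M,h)$ to $(fM,fhf^{-1})$.

\begin{lem}\label{row0}
Every element of $E^2_{2,0}$ is finite.
\end{lem}

\begin{proof}
The row $E^1_{*,0}$ is the cellular chain complex of $\B/\I$. The cells containing no split bounding pair span a subcomplex. By Lemmas \ref{nopair} and \ref{pair}(ii), $t_x$ acts trivially on this subcomplex in degree 2.

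A cell contains at most one bounding pair. So by Lemma \ref{model} the quotient complex is the direct sum, over the orbits of split pairs, of the complexes $C_{*-1}(Z,Z_0)$. Its second homology vanishes by Lemma \ref{morse}.
\end{proof}

We turn to $E_{1,1}$. Let $\A\subset E^1_{1,1}$ be spanned by the elements $(e,T_c)$, where $e$ is an edge containing a bounding pair and $c$ is a separating curve disjoint from $e$. This subgroup is preserved by the stabilizer of $x$.

\begin{lem}\label{loops}
The elements of $\A$ are cycles, and their images in $E^\infty_{1,1}$ are finite.
\end{lem}

\begin{proof}
Let $\{a,a'\}$ be the bounding pair in $e$. The endpoints of $e$ are obtained by deleting $a'$ and by deleting $a$. The curves $a,a',c$ bound a pair of pants. Apart from $a$ and $a'$, the edge has at most one curve in the handle of $c$, and at most one curve $b$ in the other side of the pair.

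If we collapse the handle to a point, $a$ and $a'$ bound an annulus containing that point. Choose a simple loop through the point which crosses the annulus once and misses $b$. Pushing the handle around this loop, in the appropriate direction, gives $g\in D_c$ with $g(a)=a'$. This $g$ carries one endpoint of $e$ to the other.

Let $\Z^2$ act on the real line, with the first generator acting trivially and the second by unit translation. Map $\Z^2$ to $\I$ by $T_c$ and $g$, and map the line equivariantly to $\B$ by sending $[0,1]$ to $e$. By naturality of the spectral sequence, $\pm(e,T_c)$ is a cycle representing $\{T_c,g\}$. Now apply Corollary \ref{torus}.
\end{proof}

Put $\bar E=E^1_{1,1}/(\A+d^1E^1_{2,1})$. Let $\beta=\{a,a'\}$ be a split bounding pair, and let $\W$, $Z$ and $Z_0$ be as in the appendix. Since $T_\beta$ is central in $\I_\beta$, the formula $\gamma\mapsto(\gamma,T_\beta)$ defines a chain map $C_*(\W)\to E^1_{*,1}$.

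\begin{lem}\label{mirror}
Let $e$ be an edge of $Z$ not contained in $Z_0$. Then
$$\eta=(e^+,T_\beta)+(e^-,T_\beta)$$
has finite image in $\bar E$.
\end{lem}

\begin{proof}
The edges $e^\pm$ are faces of a 2--cell $M=\{a,a',b,\tilde b,b_2\}$, where, say, $b,\tilde b\subset S_1$ and $b_2\subset S_2$. The edge $e^+$ omits $a'$, the edge $e^-$ omits $a$, and the other edges of $M$ contain $\beta$. Choose the label $b$ so that $x=m_1b+m_2b_2+ka$ with $m_1,m_2>0$. Let $c\subset S_2$ be a separating curve disjoint from $b_2$. The boundary of $(M,T_c)$ gives
\begin{equation}\label{same}
(e^+,T_c)=(e^-,T_c)\quad\text{in }\bar E.
\end{equation}

The curves $a,b,\tilde b,c$ bound a four-holed sphere which contains $a'$. Its lantern relation is
$$T_c=(T_{a'}T_a^{-1})(T_{b'}T_b^{-1})(T_{\tilde b'}T_{\tilde b}^{-1}),$$
up to the order of the factors. Here $b,b',c$ bound a pair of pants, and so do $\tilde b,\tilde b',c$. All three factors lie in $\I_{e^+}$, and the first is $T_\beta^{-1}$. Exchanging $a$ and $a'$ gives a similar relation in $\I_{e^-}$, with first factor $T_\beta$. Substituting in (\ref{same}), we get
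$$\eta=\xi+\tilde\xi\quad\text{in }\bar E,$$
where $\xi$ is the difference of the two terms involving $T_b^{-1}$, and $\tilde\xi$ is the difference of the two terms involving $T_{\tilde b}^{-1}$.

Let $u=t_{b,b_2}$ and $\tilde u=t_{\tilde b,b_2}$. These fix $x$, so they act on $\bar E$. One side of the pair $\{b,b'\}$ contains the handle of $c$, and its interior meets $e^+$ only in $b_2$. By Lemma \ref{pants}, $u$ is induced by a multitwist supported in that side and disjoint from $b_2$. So $u$ fixes $(e^+,T_{b'}T_b^{-1})$. The same holds for $e^-$, so $u$ fixes $\xi$. Likewise $\tilde u$ fixes $\tilde\xi$. Hence
$$(u-1)(\tilde u-1)\eta=0\quad\text{in }\bar E.$$

By Lemma \ref{pants} again, $\eta$ is fixed by $U(\Z a+\Z b)$ and by $U(\Z a+\Z b_2)$. All the operators in sight commute, and $\tilde b=\pm b\pm a$ in $H$. So on the span of the translates of $\eta$ we have $\tilde u=u^{\pm1}$, and $t_x=u^{m_1m_2}$ by (\ref{expand}). Therefore $(t_x-1)^2\eta=0$ in $\bar E$.
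\end{proof}

\begin{lem}\label{row1}
Every element of $E^\infty_{1,1}$ is finite.
\end{lem}

\begin{proof}
The group $E^\infty_{1,1}$ is a quotient of $E^2_{1,1}$. By Lemma \ref{loops}, it suffices to show that every cycle $\zeta\in E^1_{1,1}$ has finite image in $\bar E$.

Let $\PP$ be the sum of the images of the groups $C_1(\W)$, over all split pairs. It is preserved by $t_x$. We claim that $E^1_{1,1}$ is spanned by $\PP$, $\A$ and finite elements. Edges of types (a) and (c) in Lemma \ref{nopair} contribute only finite elements. By that lemma and Lemma \ref{pair}(iii), the other edges contribute elements of $\A$, and elements $(e,T_\beta)$ where $e\cup\beta$ is a cell containing $\beta$. Such an element lies in $\PP$ if $\beta$ is split. Otherwise it is fixed by $t_x$, by Lemma \ref{pair}(ii). This proves the claim.

After multiplying $\zeta$ by an admissible polynomial in $t_x$ and subtracting an element of $\A$, we may therefore assume that
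$$\zeta=\sum_\beta(\gamma_\beta,T_\beta),\qquad\gamma_\beta\in C_1(\W),$$
with one term for each of finitely many orbits of split pairs.

To use the condition $d^1\zeta=0$, we apply Mess's theorem \cite{Me}. It says that $H_1(\I_2)$ is free abelian on the unordered splittings of $V$ into two orthogonal unimodular planes, and that a separating twist represents the splitting it induces. For each vertex $v$ of $\B$ and each curve $b\in v$, (\ref{ext}) gives a homomorphism $\I_v\to\I_b\to H_1(\I_2)$. Together these define a homomorphism $\mu$ from $E^1_{0,1}$ to the free abelian group on triples $([v],y,\sigma)$. Here $[v]$ is the set of homology classes of the curves of a vertex, $y\in[v]$, and $\sigma$ is a splitting of $y^\perp/y$.

Consider the image of $T_\beta=T_aT_{a'}^{-1}$ in $\I_2$. If we cut along $a$, it is the inverse of a separating twist, whose splitting $\sigma_\beta$ is given by the two sides of $\beta$. If we cut along $a'$, it is a separating twist with the same splitting. If we cut along a non-separating curve inside one of the sides, then $a$ and $a'$ become isotopic, and the image is trivial. So $\mu(z,T_\beta)=0$ for a vertex $z$ of $Z_0$, while for any other vertex $z$ of $Z$,
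$$\mu(z^-,T_\beta)=-\mu(z^+,T_\beta)=([z^+],[a],\sigma_\beta).$$
This triple determines the orbit of $\beta$, by Lemma \ref{pair}(iv), and it determines $z$, by Lemma \ref{model}. Since $\mu(d^1\zeta)=0$, we conclude that for each $\beta$
$$\partial\gamma_\beta=\sum_z n_z(z^++z^-)\quad\text{in }C_0(\W,Z_0),$$
for some integers $n_z$.

By Lemma \ref{morse} there is $\gamma\in C_1(Z,Z_0)$ with $\partial\gamma=\sum n_zz$. Then $\gamma_\beta-\gamma^+-\gamma^-$ is a cycle of $(\W,Z_0)$. By Lemma \ref{morse} again, it is a boundary plus a chain in $Z_0$. Boundaries vanish in $\bar E$. The edges of $Z_0$ have type (c), so they contribute finite elements. Finally, $(\gamma^++\gamma^-,T_\beta)$ has finite image in $\bar E$ by Lemma \ref{mirror}.
\end{proof}

\section{Proof of Theorem \ref{main}}

Let $x\in H$ be primitive. The group $H_2(\I)$ has a $t_x$--invariant filtration with quotients $E^\infty_{0,2}$, $E^\infty_{1,1}$ and $E^\infty_{2,0}$. All elements of the last two are $t_x$--finite, by Lemmas \ref{row1} and \ref{row0}.

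The subgroup $E^\infty_{0,2}$ is spanned by the images of the groups $H_2(\I_v)$, for the vertices $v$ of $\B$. Let $v$ consist of the curves $a_i$, so that $x=\sum n_ia_i$ with $n_i\in\Z$. A class coming from $\I_v$ comes from each $\I_{a_i}$. By Proposition \ref{curve}, it is finite for each of the commuting elements $t_{a_i}$ and $t_{a_i,a_j}$. By (\ref{expand}) it is $t_x$--finite.

Thus every element of $H_2(\I)$ is $t_x$--finite, and Lemma \ref{bounded} completes the proof. \qed

\section{Appendix: Cells of the complex of cycles}

We recall the complex from \cite{BBM}, in the form given in \cite{HM}, and then describe its cells in genus 3.

Fix a primitive $x\in H$. A \emph{cell} is an oriented multicurve $M$ with two properties: $x$ is a real combination of its curves with positive coefficients, and no non-trivial combination with non-negative coefficients is null-homologous. The non-negative combinations representing $x$ form a polytope. Its dimension is one less than the number of components of $\Sigma-M$, and its faces correspond to the cells contained in $M$. These polytopes fit together to form the complex $\B$, and $\B$ is contractible \cite{BBM,HM}. An element of $\I$ which preserves a cell fixes each of its curves.

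A cell has no separating curves. Its curves span an isotropic summand $L_M$ of $H$ which contains $x$. A \emph{bounding pair} is a pair of disjoint, non-isotopic, non-separating curves, oriented so as to be homologous. Two curves of a cell whose union separates $\Sigma$ form a bounding pair.

\begin{lem}\label{nopair}
Let $M$ be a cell of dimension 1 or 2 which contains no bounding pair. Then $t_x$ is induced by a mapping class fixing $M$. If $M$ is an edge, then one of the following holds.
\begin{enumerate}
\item[(a)] $M$ is the boundary of a pair of pants, and $t_x$ acts trivially on $H_1(\I_M)$.
\item[(b)] $M$ is the boundary of a pair of pants together with a fourth curve, and $\I_M$ is generated by maps $T_aT_{a'}^{-1}$, where $\{a,a'\}$ is a bounding pair, $a\in M$, and $a'$ is disjoint from $M$.
\item[(c)] $M$ cuts $\Sigma$ into two four-holed spheres, and $\I_M$ is finitely generated.
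\end{enumerate}
\end{lem}

\begin{proof}
The dual graph of $M$ has first Betti number at most 3, and it cannot be disconnected by removing one or two edges. If it has two vertices, they are joined by three or four edges, which gives the three configurations listed. If it has three vertices, it has exactly five edges and no loops. Then $\Sigma-M$ consists of two pairs of pants, which share one curve, and a four-holed sphere.

In every case some planar component of $\Sigma-M$ has a basis of $L_M$ among its boundary curves. By Lemma \ref{pants}, all of $U(L_M)$ is induced by mapping classes fixing $M$. In case (a), $t_x$ is induced by a multitwist along $M$, which centralizes $\I_M$.

In cases (b) and (c), $L_M$ has rank 3. The twists about the four curves of $M$ map to part of a basis of $U(L_M)\cong\Z^6$. So $\I_M$ is identified with the kernel of a surjection $\Phi$ from the pure mapping class group of $\Sigma-M$ onto $\Z^2$.

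In case (c), the source of $\Phi$ is a product of two free groups of rank 2, each of which maps onto $\Z^2$. The kernel is a fiber product of finitely generated groups over a finitely presented group, so it is finitely generated.

In case (b), the source is the fundamental group of the moduli space of five points on the sphere. Place the two points coming from the fourth curve at $0$ and $\infty$. The moduli space becomes the complement of the three divisors $z_i=z_j$ in the torus $(\mathbb C^*)^3/\mathbb C^*$. The meridians of these divisors are the twists about curves enclosing two of the three curves of the pair of pants. Such a curve $a'$ forms a bounding pair with the third curve $a$, so its twist lies in $\ker\Phi$ and corresponds to $T_{a'}T_a^{-1}$. The meridians generate a normal subgroup with quotient $\Z^2$, and this subgroup must therefore be $\ker\Phi$.
\end{proof}

Now let $\beta=\{a,a'\}$ be a bounding pair with $\langle a,x\rangle=0$, and put $T_\beta=T_aT_{a'}^{-1}$. The sides $S_1,S_2$ of $\beta$ are two-holed tori. They determine a splitting $a^\perp/a=V_1\oplus V_2$. We call $\beta$ \emph{split} if both components $x_1\in V_1$ and $x_2\in V_2$ of $x$ are non-zero.

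\begin{lem}\label{pair}
Let $M$ be a cell such that $M\cup\beta$ is a multicurve.
\begin{enumerate}
\item[(i)] Besides $a$ and $a'$, $M$ has at most two curves in each $S_i$, and they do not separate $S_i$. In particular, a cell contains at most one bounding pair.
\item[(ii)] If $\beta$ is not split, then $t_x$ is induced by a multitwist which fixes $M\cup\beta$.
\item[(iii)] If $M$ is an edge containing $\beta$, then $\I_M$ is generated by $T_\beta$ and twists about separating curves disjoint from $M$.
\item[(iv)] The $\I$--orbit of $\beta$ is determined by the class of $a$ and the unordered splitting $\{V_1,V_2\}$.
\item[(v)] Two oriented non-separating curves of $S_i$ with the same homology class differ by an element of $\I_\beta$ supported in $S_i$. The same holds for two pairs of disjoint, non-isotopic such curves.
\end{enumerate}
\end{lem}

\begin{proof}
A non-peripheral curve which separates $S_i$ also separates $\Sigma$. Two disjoint, non-isotopic, non-separating curves $b,\tilde b$ of $S_i$ cut it into two pairs of pants, and satisfy $\tilde b=\pm b\pm a$ in $H$. This gives (i).

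For (ii), suppose $x_2=0$. If $x_1=0$, use $T_a$. Otherwise $M$ has a curve $b$ inside $S_1$, and $x\in\Z a+\Z b$. Choose $\tilde b$ as above, taking it from $M$ if possible, and apply Lemma \ref{pants} to $a,b,\tilde b$.

Let $G_i$ be the pure mapping class group of the interior of $S_i$. By the Birman exact sequence, $G_i$ is an extension of $\mathrm{SL}_2(\Z)$ by a free group of rank 2. It induces every automorphism of $H_1(S_i)\subset H$ which fixes $a$ and preserves the intersection form. The kernel $N_i$ of this action is the commutator subgroup of the free group, and it is generated by twists about curves which separate $\Sigma$.

For an oriented non-separating curve $b\subset S_i$, the stabilizer of $b$ in $G_i$, taken modulo $T_b$, is free on $T_{\tilde b}$ and $T_c$. Here $c$ is a suitable separating curve. The twists $T_b$ and $T_{\tilde b}$ map to a basis of the group $\Z^2$ of those automorphisms which fix the class of $b$.

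It follows that the stabilizer of $b$ in $N_i$ is generated by twists about separating curves disjoint from $b$. An edge containing $\beta$ has at most one curve inside each side, and a product of powers of $T_a$ and $T_{a'}$ which lies in $\I$ is a power of $T_\beta$. This proves (iii).

For (v), some element of $G_i$ carries one curve or pair to the other. For pairs, this is because the homology classes determine on which side of each curve the pair of pants adjacent to $a$ lies. We then correct the element by powers of $T_b$ and $T_{\tilde b}$ so that it lies in $N_i$.

For (iv), label the sides so that $S_1$ lies to the left of $a$; exchanging $a$ and $a'$ exchanges the sides. The mapping class group is transitive on ordered bounding pairs. By the description of $G_i$ above, the stabilizer of $(a,a')$ induces every element of $\Sp$ which fixes $a$ and preserves $V_1$ and $V_2$. This proves (iv).
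\end{proof}

Suppose that $\beta$ is split. Let $\W$ be the quotient by $\I_\beta$ of the union of the closed cells containing $\beta$. We describe it explicitly. Write
$$x=m_1y_1+m_2y_2+na,$$
where $m_i>0$ and $y_i\in H_1(S_i)$ has primitive image in $V_i$.

Let $Y_i$ be the graph with a vertex for each $k\in\Z$, a segment of length $m_i$ from $k$ to $k+1$, and an infinite ray issuing from each vertex. Define $\ell_i\colon Y_i\to\mathbb R$ to be $m_ik+s$ at distance $s$ from $k$ along the segment to $k+1$, and also at distance $s$ along the ray from $k$. Give $Y_1\times Y_2$ the function $\ell=\ell_1+\ell_2$, and put
$$Z=\{\ell\leq n\},\qquad Z_0=\{\ell=n\}.$$
The open cells of $Z$ are the intersections of the open cells of $Y_1\times Y_2$ with $\{\ell<n\}$ and with $Z_0$.

\begin{lem}\label{model}
There is an identification
$$\W=\{(z,w,w')\ :\ z\in Z,\ \ w,w'\geq0,\ \ w+w'=n-\ell(z)\},$$
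where $w$ and $w'$ are the coefficients of $a$ and $a'$. The open cells containing $\beta$ are the products of the open cells of $Z-Z_0$ with an open interval. A vertex of $Z-Z_0$ is determined by the homology classes of its curves. The edges of $Z_0$ have type {\rm(c)}.
\end{lem}

\begin{proof}
Consider a point of a closed cell containing $\beta$. Its part inside $S_i$ represents $x_i$ in $V_i$. By Lemma \ref{pair}(i), that part has one of the forms
\begin{align*}
&m_ib,\\
&(m_i-s)b+s\tilde b,\quad\text{where }[\tilde b]=[b]+[a]\text{ and }0<s<m_i,\\
&(m_i+s)b+s\tilde b,\quad\text{where }[\tilde b]=[a]-[b]\text{ and }s>0,
\end{align*}
with $[b]=y_i+ka$ for some $k$. The remaining possibility $[\tilde b]=-[a]-[b]$ is excluded, since $a+b+\tilde b$ would be null-homologous.

By Lemma \ref{pair}(v), the $\I_\beta$--orbits of these parts are the vertices of $Y_i$, the points of its segments and the points of its rays. In each case the homology class is $m_iy_i+\ell_ia$. This gives $w+w'=n-\ell$.

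Conversely, take any two such parts together with $a$ and $a'$. Projecting to $V_1$ and $V_2$ shows that there is no non-trivial non-negative relation among the curves. So if $\ell<n$ they form a cell, and the points with $\ell=n$ lie in the closures of such cells. An edge of $Z_0$ has two curves inside each side and omits $a$ and $a'$, so it cuts $\Sigma$ into two four-holed spheres.
\end{proof}

Thus $\W$ contains two copies of $Z$, given by $w'=0$ and by $w=0$, and they meet in $Z_0$. For a chain $\gamma$ in $Z$, we write $\gamma^+$ and $\gamma^-$ for its copies in the first and the second.

\begin{lem}\label{morse}
For $j=0,1$ we have $H_j(Z,Z_0)=H_j(\W,Z_0)=0$.
\end{lem}

\begin{proof}
The space $\W$ deformation retracts, relative to $Z_0$, onto either copy of $Z$. So it suffices to treat $Z$.

On each cell of $Y_1\times Y_2$, the function $\ell$ attains its minimum at a single vertex. The complex $C_*(Z,Z_0)$ has a basis consisting of the cells for which this minimum is less than $n$. The cells with minimum at least $r$ span a subcomplex. These subcomplexes vanish for $r\geq n$, and they exhaust the complex as $r\to-\infty$.

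At each vertex of $Y_i$ there are exactly two edges along which $\ell_i$ increases. So the associated graded complex is a direct sum of copies of $D\otimes D$, where $D$ is the surjection $\Z^2\to\Z$ placed in degrees 1 and 0. Its homology is concentrated in degree 2.
\end{proof}

\begin{thebibliography}{99}

\bibitem{BBM} M. Bestvina, K.-U. Bux, D. Margalit, \emph{The dimension of the Torelli group}, J. Amer. Math. Soc. 23 (2010) 61--105

\bibitem{Br} K. S. Brown, \emph{Cohomology of groups}, Graduate Texts in Mathematics 87, Springer (1982)

\bibitem{FM} B. Farb, D. Margalit, \emph{A primer on mapping class groups}, Princeton University Press (2012)

\bibitem{G1} A. A. Gaifullin, \emph{On a spectral sequence for the action of the Torelli group of genus 3 on the complex of cycles}, Izv. Math. 85 (2021) 1060--1127

\bibitem{G2} A. A. Gaifullin, \emph{Finite generation, algebraicity, and representation stability for homology of Torelli groups}, preprint (2026)

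\bibitem{HM} A. Hatcher, D. Margalit, \emph{Generating the Torelli group}, Enseign. Math. 58 (2012) 165--188

\bibitem{J1} D. Johnson, \emph{The structure of the Torelli group I: A finite set of generators for $\I$}, Ann. of Math. 118 (1983) 423--442

\bibitem{J2} D. Johnson, \emph{The structure of the Torelli group III: The abelianization of $\I$}, Topology 24 (1985) 127--144

\bibitem{K} R. Kirby (editor), \emph{Problems in low-dimensional topology}, in: Geometric topology (Athens, GA, 1993), Amer. Math. Soc. (1997) 35--473

\bibitem{Ma} J. D. Masters, \emph{Virtual Betti numbers of genus 2 bundles}, Geom. Topol. 6 (2002) 541--562

\bibitem{Me} G. Mess, \emph{The Torelli groups for genus 2 and 3 surfaces}, Topology 31 (1992) 775--790

\bibitem{MP} D. Minahan, A. Putman, \emph{The second rational homology of the Torelli group}, preprint (2025)

\bibitem{Ta} O. I. Tavgen, \emph{Bounded generation of Chevalley groups over rings of algebraic $S$--integers}, Math. USSR-Izv. 36 (1991) 101--128

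\bibitem{Ts} B. Tshishiku, \emph{Borel's stable range for the cohomology of arithmetic groups}, J. Lie Theory 29 (2019) 1093--1102

\end{thebibliography}

\end{document}
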